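\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P^{n-1}}
\newcommand{\LL}{\mathcal L}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Interior regularity in domains of finite type]{Interior regularity of the complex Monge--Amp\`ere equation in pseudoconvex domains of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Dirichlet problem for the complex Monge--Amp\`ere equation, with general boundary data, in a smooth bounded pseudoconvex domain of finite type in $\C^n$, $n\ge2$. Such a domain need not have a strict barrier, and solutions with smooth data may be merely H\"older continuous up to the boundary. We prove that this loss does not reach the interior. If the right-hand side is smooth and positive and the boundary data are $C^{1,\beta}$ with $\beta>1-2/n$, then the solution is smooth inside. If the right-hand side vanishes and the boundary data are $C^{1,1}$, then the solution is locally $C^{1,1}$. Both statements are sharp, and the second holds in every smooth bounded pseudoconvex domain with trivial Levi core. The main tool is a construction of quasiderivatives by duality.
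\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the interior regularity of the plurisubharmonic (psh) solution of
\begin{equation}\tag{\textbf{MA}}\label{MA}
\det(u_{j\bar k})=f\ \text{ in }D,\qquad u=g\ \text{ on }\pa D,
\end{equation}
where $D\subset\C^n$, $n\ge2$, is a smooth bounded pseudoconvex domain. Our starting point is the work of Zhou \cite{Z1}. Following Krylov \cite{K2}, he showed that for rotation-invariant degenerate Bellman equations, $C^{1,1}$ boundary data give solutions that are $C^{1,1}$ inside. He assumes a strict barrier, that is, a defining function $\psi$ of class $C^3$ with $L^\alpha\psi\le-1$ for all controls $\alpha$. Problem \eqref{MA} is a Bellman problem \cite{Ga}, and for it this assumption means that $D$ is strictly pseudoconvex.

In strictly pseudoconvex domains the theory is well developed. Bedford and Taylor \cite{BT} proved the interior $C^{1,1}$ estimate in the ball, and Zhou \cite{Z2} extended it to all such domains. For smooth data, the solution is smooth up to the boundary if $f>0$ \cite{CKNS}, and $C^{1,1}$ up to the boundary if $f=0$ \cite{K1}. Guan \cite{Gu} replaced strict pseudoconvexity by the existence of a smooth strict subsolution.

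In weakly pseudoconvex domains these global results fail. If $D$ has finite type in the sense of D'Angelo, solutions are H\"older continuous on $\bar D$, with an exponent that depends on the type \cite{Co,Li,HK}. Bharali and Masanta \cite{BM} showed that one point of type $m>2$ prevents any exponent above $2/m$, for a suitable smooth $g$ and every smooth $f>0$. So there is in general no smooth subsolution, and even the gradient has no boundary estimate. The remaining question is whether the solution is regular inside. For general boundary data we know of no earlier interior Lipschitz estimate on this class of domains.

Our main results are as follows. Let $D$ have finite type.
\begin{itemize}
\item If $f$ is smooth and positive and $g\in C^{1,\beta}$ with $\beta>1-2/n$, then $u\in C^\infty(D)$. This holds in every dimension and for every type.
\item If $f=0$, then $u$ is as regular inside as $g$ is on the boundary, on the whole H\"older scale up to $C^{1,1}$. Many domains of infinite type are also allowed here.
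\end{itemize}

Krylov and Zhou differentiate the value function along \emph{quasiderivatives} of the controlled diffusion, which must be tangent to $\pa D$ at the exit time. They define these by explicit formulas and control them by the strict barrier. We keep their scheme, including the use of Girsanov's theorem, but obtain the quasiderivatives by duality. The obstruction to their existence turns out to be a positive Legendrian current attached to the conormal bundle of $\pa D$, and we prove that there is no such current.

Section \ref{s2} states the theorems, and Section \ref{s3} describes the proof.

Throughout, $p\cdot v=\sum_jp_jv^j$, $\pa\phi=(\phi_{z^j})$, and $\LL\phi(v)=\sum\phi_{j\bar k}v^j\bar v^k$ is the Levi form. For $0<\gamma\le1$ we write $C^\gamma$ for $C^{0,\gamma}$, and for $1<\gamma\le2$ we write $C^\gamma$ for $C^{1,\gamma-1}$. In particular, the exponents $\gamma=1,2$ refer to $C^{0,1}$ and $C^{1,1}$. Positive constants $c,C$ may change from line to line.

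\section{Statement of main theorems}\label{s2}

Let $D=\{\rho<0\}$ be bounded and pseudoconvex, with $\rho\in C^\infty(\C^n)$ and $\pa\rho\ne0$ on $\pa D$.

\begin{assumption}\label{a1}
Every nonempty compact set $S\subset\pa D$ contains a point $a$ with the following property. There are smooth real functions $r_1,\dots,r_l$ near $a$, vanishing on $S$, such that $\LL\rho(v)>0$ at $a$ for every $v\neq0$ with
$$\pa\rho(a)\cdot v=\pa r_1(a)\cdot v=\dots=\pa r_l(a)\cdot v=0.$$
\end{assumption}

\begin{assumption}\label{a2}
For every $N$ there is a psh function $\lambda\in C^\infty(\bar D)$ with $0\le\lambda\le1$ and $\LL\lambda(v)\ge N|v|^2$ on $\pa D$.
\end{assumption}

\begin{remark}
Both assumptions hold in domains of finite type, by Catlin \cite{C1,C2}. Assumption \ref{a2} is his property (P). He also proves that there are compact sets $\pa D=S_0\supset\dots\supset S_m=\emptyset$ such that, near each point of $S_i\setminus S_{i+1}$, the set $S_i$ lies in a submanifold of $\pa D$ on whose complex tangent spaces the Levi form is positive definite. To get Assumption \ref{a1}, take the largest $i$ with $S\subset S_i$ and any $a\in S\setminus S_{i+1}$.

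In general, Assumption \ref{a1} says that the Levi core of Dall'Ara and Mongodi \cite{DM} is trivial, and it implies Assumption \ref{a2} by a theorem of Treuer \cite{Tr}. It allows points of infinite type, as in the domain $\{\exp(1-|z_1|^{-1})+|z_2|^2<1\}$.
\end{remark}

Under Assumption \ref{a2}, for all continuous $g$ and all $0\le f\in C(\bar D)$, problem \eqref{MA} has a unique psh solution $u\in C(\bar D)$ in the sense of Bedford and Taylor \cite{Si,Bl}.

\begin{theorem}\label{t1}
Suppose that Assumptions \ref{a1} and \ref{a2} hold, for instance that $D$ has finite type. Let $f=0$ and $g\in C^\gamma(\pa D)$ with $0<\gamma\le2$. Then for every open set $D'\Subset D$,
$$\|u\|_{C^\gamma(D')}\le C(D,D',\gamma)\,\|g\|_{C^\gamma(\pa D)}.$$
In particular, $g\in C^{1,1}(\pa D)$ implies $u\in C^{1,1}_{loc}(D)$.
\end{theorem}

\begin{theorem}\label{t2}
Suppose that $D$ has finite type. Let $f$ be H\"older continuous on $\bar D$, and smooth and positive in $D$. If $g\in C^{1,\beta}(\pa D)$ with $1-2/n<\beta\le1$, then $u\in C^\infty(D)$.
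\end{theorem}

\begin{remark}
Both theorems are sharp already in the ball. For $f=0$, the solution $u=|\re z_1|^\gamma$, $1\le\gamma<2$, shows that nothing is gained inside. The solution with smooth data $g=(2|z_1|^2-1)^2$ in $\C^2$ is $\max(2|z_1|^2-1,0)^2+\max(2|z_2|^2-1,0)^2$, which is not twice differentiable. For Theorem \ref{t2}, the function $(1+|z_1|^2)|(z_2,\dots,z_n)|^{2-2/n}$ is of class $C^{2-2/n}$, has a smooth positive right-hand side, and is singular inside; see \cite{BD}.
\end{remark}

\begin{remark}
We do not prove a $C^{1,1}$ estimate for general degenerate $f\ge0$, as \cite{Z2} does in the strictly pseudoconvex case. Also, our constants come from a compactness argument, so we obtain no rate for their growth as $D'$ approaches $D$.
\end{remark}

\section{Outline and strategy of the proof}\label{s3}

When $f=0$, the value $u(z_0)$ is the infimum of $Eg(z_\tau)$ over conformal martingales $dz=\sigma\,dW$ that start at $z_0$ and are stopped at the boundary. To bound $u$ from above near $z_0$, we perturb an almost optimal martingale in the direction of a quasiderivative
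$$d\xi_t=A_t\,dW_t-\sigma_t\pi_t\,dt .$$
Tangency at the exit time, $\re(\pa\rho(z_\tau)\cdot\xi_\tau)=0$, is a linear Riemann--Hilbert problem for $(A,\pi)$. We must solve it with bounds independent of $\sigma$.

The dual objects are holomorphic martingales $p_t$ that are almost conormal at the exit time and almost annihilate $dz$. They resemble the conormal lifts that measure the defect of an analytic disc \cite{Tu}. If the bounds fail, the occupation measures of $(z_t,[p_t])$ converge to a Legendrian current in $\bar D\times\PP$. This use of currents is in the spirit of \cite{DS,HL}. Section \ref{s5} excludes such currents by means of a barrier with a logarithmic pole along the conormal directions. Section \ref{s6} solves the Riemann--Hilbert problem. In Section \ref{s7} we apply the solution twice and obtain tangency to second order, which is why no boundary gradient estimate is needed.

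Section \ref{s8} treats $f>0$. Theorem \ref{t1} forces $u$ to lie strictly below the solution with $f=0$, and a maximum principle on the singular set of $u$ then shows that this set is empty.

\section{Auxiliary results}\label{s4}

Besides the comparison principle of Bedford and Taylor, we use the following known facts.
\begin{enumerate}
\item[(F1)] \cite{DF} One can choose $\rho$ so that $-(-\rho)^\eta$ is strictly psh in $D$ for some $\eta\in(0,1)$. We fix such a $\rho$. Then $D_\delta=\{\rho<-\delta\}$ is smooth and strictly pseudoconvex for small $\delta>0$.
\item[(F2)] \cite{CKNS} In a smooth strictly pseudoconvex domain, \eqref{MA} with smooth $g$ and with $f$ smooth and positive on the closure has a solution that is smooth up to the boundary.
\item[(F3)] \cite{BT} In a ball $B$, if $f$ is constant, then $|D^2u|\le C_B(\|g\|_{C^{1,1}}+f^{1/n})$ in the concentric ball $\frac12B$.
\item[(F4)] \cite{C3,HK} If $D$ has finite type and $f\ge0$ and $g$ are H\"older continuous, then $u$ is H\"older continuous on $\bar D$.
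\item[(F5)] \cite[Corollary 1.1]{DH} A psh solution of class $C^{1,\beta}$, $\beta>1-2/n$, with $f$ smooth and positive, is smooth. We need this only for $\beta$ close to $1$, where it follows from \cite[Theorem 1.2]{LLZ} and Schauder theory.
\end{enumerate}

Let $W$ be a Wiener process in $\C^n$, normalized by $dW^jd\bar W^k=\delta^{jk}dt$, with its augmented natural filtration $(\mathcal F_t)$. We write $E_t$ for the conditional expectation and $\|\cdot\|_s$ for the $L^s(P)$ norm. For matrices, $|\cdot|$ is the Hilbert--Schmidt norm.

A process $z_t=z_0+\int_0^t\sigma\,dW$ with $z_0\in D_\delta$ is \emph{$\delta$-admissible} if $|\sigma_t|=1$ before its exit time $\tau$ from $D_\delta$, and $\sigma_t=0$ afterwards. All other integrands are also predictable and vanish after $\tau$. A \emph{holomorphic martingale} is a $\C^n$-valued martingale of the form $p_t=p_0+\int_0^t\Pi\,dW$. Let $\sigma_k,\Pi_k$ denote the columns of $\sigma,\Pi$. By It\^o's formula, the drift of $\phi(z_t,p_t)$ is $\sum_k\LL\phi(\sigma_k,\Pi_k)$.

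Taking $\phi=|z|^2$ gives $E_T(\tau-T)\le C$ for all stopping times $T\le\tau$. Hence $E\tau+E\tau^2\le C$, with $C$ depending only on $D$. We put
$$[\pi]_s=\Big(E\int_0^\tau|\pi_t|^sdt\Big)^{1/s}.$$

\begin{lemma}\label{carleson}
Let $1<s<\infty$. Let $\theta_t\ge0$ satisfy $E_T\int_T^\tau\theta\,dt\le b$ for all stopping times $T\le\tau$. Then
\begin{equation}\label{car}
E\int_0^\tau\theta_t|E_tG|^sdt\le C_s\,b\,E|G|^s,\qquad
\Big\|\int_0^\tau|\pi|\,dt\Big\|_s\le C[\pi]_s
\end{equation}
for all $G$ and $\pi$, where $C=C(D,s)$.
\end{lemma}

\begin{proof}
Stopping when $|E_tG|$ first exceeds $x$ gives
$$E\int_0^\tau\theta\,1_{|E_tG|>x}\,dt\le bP\big(\sup_t|E_tG|>x\big).$$
Integrate against $sx^{s-1}dx$ and use Doob's inequality. The second inequality follows by duality from the first with $\theta=1$, because $E[G\int|\pi|dt]=E\int(E_tG)|\pi_t|dt$.
\end{proof}

\section{Construction of a barrier and Legendrian currents}\label{s5}

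A vector $V=(v,v')$ tangent to $\C^n\times\C^n$ at $(z,p)$, or to $\C^n\times\PP$ at $(z,[p])$, is called \emph{Legendrian} if $p\cdot v=0$. We give $\C^n\times\PP$ the product of the Euclidean metric and the Fubini--Study metric $\LL\log|p|^2$.

The first lemma is a form of the curvature asymptotics of the metric $\LL(-\log(-r))$, for which see \cite{CY}. We prove it directly.

\begin{lemma}\label{barrier}
Let $r$ be smooth and strictly psh near a closed ball $\bar O$, with $\pa r\ne0$. For $0<\ve<1$ put $\psi=\ve-r$, and on $O\cap\{\psi>0\}$ define
$$q(z,X)=\LL r(X)+\frac{|\pa r\cdot X|^2}{\psi},\qquad Q(z,p)=\max_{X\ne0}\frac{|p\cdot X|^2}{q(z,X)}.$$
Then, for $p\neq0$ and with constants independent of $\ve$:
\begin{enumerate}
\item $c\psi|p|^2\le Q\le C|p|^2$, and $Q\le C\psi|p|^2$ if $p\in\C\,\pa r(z)$;
\item $\LL\log Q(v,v')\ge-C|v|^2$ for every Legendrian vector $(v,v')$.
\end{enumerate}
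\end{lemma}

\begin{proof}
The function $Q(z,\cdot)$ is the Hermitian form dual to $q(z,\cdot)$, so $Q$ is smooth. Part (1) is immediate from the definition.

For (2), write $r_X=\sum r_jX^j$, $r_{Xv}=\sum r_{jk}X^jv^k$, $r_{X\bar v}=\sum r_{j\bar k}X^j\bar v^k$, and so on. Let $X$ be a maximizer at $(z,p)$ and put $\alpha=r_X/\psi$. Since $p\cdot v=0$, the vectors $X$ and $v$ are $q$-orthogonal:
\begin{equation}\label{orth}
r_{X\bar v}+\alpha\,\overline{r_v}=0 .
\end{equation}
Choose $Y$ with $r_Y=-r_{Xv}$ and $|Y|\le C|X||v|$. For small $\zeta\in\C$ set
$$z(\zeta)=z+\zeta v,\qquad p(\zeta)=p+\zeta v',\qquad X(\zeta)=X+\zeta(Y-\alpha v).$$
Along this curve, $\log Q\ge\log|p(\zeta)\cdot X(\zeta)|^2-\log q(z(\zeta),X(\zeta))$, with equality at $\zeta=0$. The first term on the right is harmonic, and $q\ge c|X|^2$. So it suffices to prove that $q_{\zeta\bar\zeta}\le C|X|^2|v|^2$ at $\zeta=0$.

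Let $d(\zeta)=\pa r(z(\zeta))\cdot X(\zeta)-\alpha\psi(z(\zeta))$. By \eqref{orth} and the choice of $Y$, at $\zeta=0$ we have
$$d=d_\zeta=d_{\bar\zeta}=0,\qquad d_{\zeta\bar\zeta}=r_{Xv\bar v}+r_{Y\bar v}.$$
The second term of $q$ equals $|\alpha|^2\psi+2\re(\bar\alpha d)+|d|^2/\psi$. Its $\zeta\bar\zeta$-derivative at $0$ is therefore
$$-|\alpha|^2r_{v\bar v}+2\re\,\bar\alpha\,(r_{Xv\bar v}+r_{Y\bar v}).$$
The same derivative of the first term of $q$ is
$$r_{X\bar Xv\bar v}+2\re\,r_{Xv\bar Y}+r_{Y\bar Y}+|\alpha|^2r_{v\bar v}-2\re\,\bar\alpha\,(r_{Xv\bar v}+r_{Y\bar v}).$$
All terms containing $\alpha$ cancel, and the rest is at most $C|X|^2|v|^2$.
\end{proof}

Let $\mathcal N=\{(z,[\pa\rho(z)]):z\in\pa D\}$ be the projectivized conormal bundle.

\begin{proposition}\label{nocurrent}
Suppose that Assumptions \ref{a1} and \ref{a2} hold, and let $\Gamma\subset D$ be compact. There do not exist probability measures $\nu_0$ on $\Gamma\times\PP$ and $\nu$ on $\mathcal N$, and a finite positive measure $m$ on the set of unit Legendrian vectors over $\bar D\times\PP$, such that
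\begin{equation}\label{green}
\int\phi\,d\nu-\int\phi\,d\nu_0=\int\LL\phi(V)\,dm(V)\qquad\forall\phi\in C^\infty(\C^n\times\PP).
\end{equation}
\end{proposition}

\begin{proof}
Suppose that they exist. Let $S\subset\pa D$ be the support of the projection of $\nu$. Let $m'$ be the projection to $\bar D$ of the measure $|v|^2m$, and let $\Xi$ be its support. Thus for $m$-almost every vector, either $v=0$ or $z\in\Xi$. All balls below are taken disjoint from $\Gamma$.

\emph{Step 1: two tools.} The first is a maximum principle. Let $h$ be smooth near a closed ball $\bar O$. Suppose that $h\le0$ on $S\cap O$, that $h<0$ on $\Xi\cap\pa O$, and that $h$ is strictly psh at the points of $\Xi\cap O$ where $h>0$. Then
\begin{equation}\label{mp}
h\le0\quad\text{on }\Xi\cap O .
\end{equation}
Indeed, take $\chi\in C_0^\infty(O)$ equal to $1$ near the compact set $\Xi\cap O\cap\{h\ge0\}$. Take a smooth function $b$ that vanishes on $(-\infty,0]$ and has $b',b''>0$ on $(0,\infty)$. For $\phi=\chi\, b(h)$, the left side of \eqref{green} is zero. The integrand on the right is nonnegative $m$-a.e., and it is positive where $v\neq0$, $z\in\Xi\cap O$ and $h>0$. Hence $m'(O\cap\{h>0\})=0$, which gives \eqref{mp}.

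The second tool is the function $F=(e^{k\rho/t}-1)/k$, where $k\ge2$ and $t>0$ is small. For $z$ near $\pa D$, let $\ell_z(v)\ge0$ be the Levi form of $\rho$ at the nearest boundary point, evaluated on the complex tangential part of $v$ there. We have
$$\LL\rho(v)\ge\ell_z(v)-C|v||\pa\rho\cdot v|-C|\rho||v|^2,$$
$$\LL F(v)=e^{k\rho/t}\Big(\frac{\LL\rho(v)}t+\frac{k|\pa\rho\cdot v|^2}{t^2}\Big).$$
By the Cauchy inequality, with $C_1$ independent of $k$ and $t$,
\begin{equation}\label{F}
\begin{aligned}
\LL F(v)&\ge\tfrac13\big(\ell_z(v)+|\pa\rho\cdot v|^2\big)-\tfrac{C_1}k|v|^2&&\text{if }-t/k\le\rho\le0,\\
F&\le-1/(2k)&&\text{if }\rho\le-t/k .
\end{aligned}
\end{equation}

\emph{Step 2: $\Xi\cap\pa D\subset S$.} Let $x\in\pa D\setminus S$, and let $O=B(x,\varrho)$ be disjoint from $S$. With $k=2$ put
$$h=F+\tfrac1{16}\big(1+\lambda-3|z-x|^2/\varrho^2\big).$$
Here $\lambda$ comes from Assumption \ref{a2}. Taking $N$ large and then $t$ small, we make $h$ strictly psh where $-t/2\le\rho\le0$. Also $h<0$ where $\rho\le-t/2$, and $h<0$ on $\bar D\cap\pa O$. Since $h(x)>0$, \eqref{mp} gives $x\notin\Xi$.

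\emph{Step 3: locally, $\Xi$ lies in a strictly pseudoconvex domain.} Take $a\in S$ and $r_1,\dots,r_l$ from Assumption \ref{a1}, and put $R=\sum r_j^2$. At $a$ we have $\LL R(v)=2\sum|\pa r_j\cdot v|^2$. So there is $c_0>0$ such that, for $z$ near $a$,
$$\tfrac13\big(\ell_z(v)+|\pa\rho\cdot v|^2\big)+\LL R(v)\ge3c_0|v|^2 .$$
Fix $k\geq2$ with $C_1/k\le c_0$. Fix a ball $O$ centered at $a$, on whose closure this inequality holds, $R<1/(2k)$, and $R=0$ on $S$. Choose a smooth $\chi_0\ge0$ that vanishes near $a$, is positive on $\pa O$, and has $\LL\chi_0(v)\le c_0|v|^2$.

By Step 2, the compact set $\Xi\cap\pa O\cap\{R\ge\chi_0\}$ does not meet $\pa D$. Fix $t$ so small that this set lies in $\{\rho\le-t/k\}$. By \eqref{F}, the function $h=F+R-\chi_0$ then satisfies the hypotheses of \eqref{mp}.

Put $r=F+R$. On a smaller ball $O'$ centered at $a$, the function $r$ satisfies the hypotheses of Lemma \ref{barrier}, and
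\begin{equation}\label{r}
r\le0\ \text{ on }\Xi\cap O',\qquad r=0\ \text{ and }\ \pa r=\pa\rho/t\ \text{ on }S\cap O'.
\end{equation}

\emph{Step 4: $m'(O'\cap\{r=0\})=0$.} Let $\chi\in C_0^\infty(O')$ and $j\ge1$. The Cauchy inequality gives
$$\LL(\chi^2e^{jr})(v)\ge e^{jr}(cj\chi^2-C)|v|^2,$$
with $C$ independent of $j$. By \eqref{green} and \eqref{r}, we get $cj\int_{\{r=0\}}\chi^2dm'\le C$. Let $j\to\infty$.

\emph{Step 5: the contradiction.} Let $Q$ be given by Lemma \ref{barrier}, let $\ve<1/2$, and put
$$y=\frac{\log(C|p|^2/Q)}{\log(1/\ve)}\ge0 .$$
This is a function on $(O'\cap\{r<\ve\})\times\PP$. By Lemma \ref{barrier} and \eqref{r}, it has these properties:
\begin{itemize}
\item $\LL y(V)\le C/\log(1/\ve)$ for unit Legendrian $V$;
\item $y\le C$ where $r\le0$, and $y\to0$ as $\ve\downarrow0$ where $r<0$;
\item $\liminf_{\ve\downarrow0}y\ge1$ on the part of the support of $\nu$ that lies over $O'$.
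\end{itemize}
Take $\chi\in C_0^\infty(O')$ with $\chi(a)=1$, and $\kappa>0$. Put $J=\sqrt{y+\kappa}$. Then
$$\LL J(V)=\frac{\LL y(V)}{2J}-\frac{|\pa y\cdot V|^2}{4J^3}.$$
The last term absorbs the cross term in $\LL(\chi^2J)$. So for unit Legendrian $V$,
\begin{equation}\label{J}
\LL(\chi^2J)(V)\le CJ|v|^2+\frac C{\sqrt\kappa\,\log(1/\ve)} .
\end{equation}
Apply \eqref{green} to $\phi=\vartheta(r/\ve)\chi^2J$, where $0\le\vartheta\le1$ is smooth, equals $1$ on $(-\infty,\frac14]$ and vanishes on $[\frac12,\infty)$. The cutoff is harmless, because $m$-a.e.\ vector over $O'$ has $v=0$ or $r\le0$. Let $\ve\downarrow0$. By \eqref{J}, Step 4, Fatou's lemma and dominated convergence, $\int\chi^2d\nu\le C\sqrt\kappa$. As $\kappa$ is arbitrary, this contradicts $a\in S$.
\end{proof}

\section{Construction of quasiderivatives}\label{s6}

In this section Assumptions \ref{a1} and \ref{a2} hold, $1<s<2$, the process $z$ is $\delta$-admissible, and $p$ is a holomorphic martingale bounded in $L^s$. We write $p\sigma$ for the vector $(p\cdot\sigma_k)_k$, and
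$$e=\operatorname{dist}\big(p_\tau,\R\,\pa\rho(z_\tau)\big).$$
No constant depends on $\delta$, $z$ or $p$.

\begin{lemma}\label{inner}
Let $\Gamma\subset D$ be compact and $\ve>0$. There are $C_\ve$ and $\delta_0>0$ such that, for $\delta<\delta_0$ and all $t\geq0$, almost surely on $\{t<\tau,\ z_t\in\Gamma\}$,
\begin{equation}\label{in}
|p_t|\le E_t\Big[\ve|p_\tau|+C_\ve e+C_\ve\int_0^\tau|p\sigma|\,dt'\Big].
\end{equation}
\end{lemma}

\begin{proof}
Suppose not. Then for each $j$ there are $\delta_j<1/j$, a pair $(z,p)$, a time $t$, and an event in $\mathcal F_t$ of positive probability on which \eqref{in} fails with $C_\ve=j$. Condition on this event, shift time by $t$, and divide $p$ by $|p_t|$. We get a pair with random initial values such that
\begin{equation}\label{seq}
z_0\in\Gamma,\qquad|p_0|=1,\qquad E|p_\tau|\le\frac1\ve,\qquad Ee+E\int_0^\tau|p\sigma|\,dt\le\frac1j.
\end{equation}

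Let $V_k=(\sigma_k,v_k')$ be the image of $(\sigma_k,\Pi_k)$ in the tangent space of $\C^n\times\PP$. The drift of $\log|p_t|^2$ is $\sum_k|v'_k|^2\ge0$. Let $T\le\tau$ be the time at which $|p_t|$ leaves a compact interval in $(0,\infty)$ containing $1$. Then $0\le E\log|p_T|\le\log(1/\ve)$ and $E\log^+|p_T|\le1/\ve$. Letting the interval grow, we find for $0<\kappa<1$ that
\begin{equation}\label{log}
P\big(\inf_t|p_t|\le\kappa\big)\le\frac1{\ve\log(1/\kappa)},\qquad E\int_0^\tau\sum_k|v_k'|^2dt\le2\log\frac1\ve .
\end{equation}
In particular, $p$ never vanishes.

Let $\nu_{0,j}$ and $\nu_j$ be the laws of $(z,[p])$ at the times $0$ and $\tau$. Define a measure $m_j$ on the unit vectors over $\bar D\times\PP$ by
$$\int G\,dm_j=E\int_0^\tau\sum_k|V_k|^2\,G(V_k/|V_k|)\,dt .$$
The masses are bounded by \eqref{log}, and It\^o's formula gives \eqref{green} for these measures. Pass to weak limits $\nu_0,\nu,m$ along a subsequence.

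By \eqref{seq} and \eqref{log}, $e/|p_\tau|\to0$ in probability, so $\nu$ is carried by $\mathcal N$. Moreover,
$$\int\frac{|p\cdot v|^2}{|p|^2}\,dm_j=E\int_0^\tau\frac{|p\sigma|^2}{|p|^2}\,dt\le\frac1{\kappa j}+\|\tau\|_2\,P\big(\inf_t|p_t|\le\kappa\big)^{1/2}.$$
Letting $j\to\infty$ and then $\kappa\downarrow0$, we see that $m$ is carried by the Legendrian vectors. This contradicts Proposition \ref{nocurrent}.
\end{proof}

\begin{lemma}\label{outer}
There is a compact set $\Gamma\subset D$ such that, for small $\delta$,
\begin{equation}\label{out}
E|p_\tau|^s\le C\Big(Ee^s+|p_0|^s+E\int_0^\tau1_\Gamma(z_t)|p_t|^sdt\Big).
\end{equation}
\end{lemma}

\begin{proof}
By adding a small constant vector we may assume that $p_0\ne0$. Then $p$ never vanishes, as in \eqref{log}.

We use the function of Pichorides \cite{Pi}, $h(\mu)=|\mu|^s\cos(s\varphi)$, where $\varphi\in[0,\pi/2]$ is the angle between $\mu\in\C$ and the imaginary axis. It is subharmonic on $\C$ and negative on $\R\setminus\{0\}$. Let $\omega$ be a smooth radial probability density on $\C^n$, and set
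$$U(z,p)=\int h\big(p\cdot(\overline{\pa\rho(z)}+y)\big)\,\omega(y)\,dy+\ve_1|p|^s .$$
The integral is psh in $p$. By the rotational symmetry of $\omega$, it equals $|p|^sh_1(p\cdot\overline{\pa\rho(z)}/|p|)$, where $h_1$ is a mollification of $h$. So $U$ is smooth for $p\ne0$, homogeneous of degree $s$, and strictly psh in $p$. It follows that for $z\in\bar D$,
$$\LL U(v,v')\ge c|p|^{s-2}|v'|^2-C|p|^{s-1}|v||v'|-C|p|^s|v|^2\ge-C|p|^s|v|^2 .$$
Take $\ve_1$ and the support of $\omega$ so small that $U(z,\pm\pa\rho(z))<0$ on $\pa D$. By homogeneity and compactness, $U(z_\tau,p_\tau)\le Ce^s-c|p_\tau|^s$ for small $\delta$. Since $\sup_t|p_t|\in L^s$, It\^o's formula gives
\begin{equation}\label{gar}
E|p_\tau|^s\le C_2\big(Ee^s+|p_0|^s+[p]_s^s\big).
\end{equation}

Given $N$, take $\lambda$ from Assumption \ref{a2} and a compact $\Gamma\subset D$ outside which $\LL\lambda(v)\ge N|v|^2/2$. By It\^o's formula, $\theta_t=1_{z_t\notin\Gamma}$ satisfies the hypothesis of Lemma \ref{carleson} with $b=2/N$. Hence
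$$E\int_0^\tau1_{z_t\notin\Gamma}|p_t|^sdt\le\frac{2C_s}N\,E|p_\tau|^s .$$
For large $N$ this part of $[p]_s^s$ is absorbed by the left side of \eqref{gar}.
\end{proof}

\begin{proposition}\label{RH}
Let $\Gamma_0\subset D$ be compact and $2<q<\infty$. There are $C$ and $\delta_0>0$ with the following property. Let $\delta<\delta_0$, let $z$ be $\delta$-admissible with $z_0\in\Gamma_0$, and let $\varphi\in L^q(\mathcal F_\tau)$ be real. Then there are a matrix process $A$ and a $\C^n$-valued process $\pi$ such that
\begin{gather}
\re\Big[\pa\rho(z_\tau)\cdot\Big(\int_0^\tau A\,dW-\int_0^\tau\sigma\pi\,dt\Big)\Big]=\varphi,\label{rh}\\
\Big\|\int_0^\tau A\,dW\Big\|_q+[\pi]_q\le C\|\varphi\|_q .\notag
\end{gather}
\end{proposition}

\begin{proof}
Let $s=q/(q-1)$. We first claim that every holomorphic martingale bounded in $L^s$ satisfies
\begin{equation}\label{dual}
\|p_\tau\|_s\le C\big(\|e\|_s+[p\sigma]_s\big).
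\end{equation}
Take $\Gamma\supset\Gamma_0$ as in Lemma \ref{outer}, and let $G$ be the random variable in brackets in \eqref{in}. By \eqref{in} and \eqref{car}, the last two terms in \eqref{out} are at most $C\|G\|_s^s$, with $C$ independent of $\ve$. By \eqref{car} again,
$$\|G\|_s\le\ve\|p_\tau\|_s+CC_\ve\big(\|e\|_s+[p\sigma]_s\big).$$
Choosing $\ve$ small proves \eqref{dual}.

Let $T(A,\pi)$ be the left side of \eqref{rh}. By \eqref{car}, $T$ is a bounded operator from the real Banach space of pairs with norm $\|\int A\,dW\|_q+[\pi]_q$ to the real space $L^q(\mathcal F_\tau)$. By the closed range theorem, it suffices to prove that $\|\mu\|_s\le C\|T^*\mu\|$ for all real $\mu\in L^s(\mathcal F_\tau)$.

By martingale representation, every $\C^n$-valued martingale is the sum of a holomorphic martingale and an integral against $d\bar W$. By the Burkholder--Davis--Gundy inequalities, this splitting is bounded in $L^s$ and in $L^q$. Write
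$$H_t:=E_t[\mu\,\pa\rho(z_\tau)]=p_t+n_t,\qquad n_t=\int_0^t\Pi'd\bar W .$$
Since $dW^jdW^k=0$,
$$E[\mu\,T(A,\pi)]=\re E\Big[n_\tau\cdot\int_0^\tau A\,dW\Big]-\re E\int_0^\tau H_t\cdot\sigma_t\pi_t\,dt .$$
The variable $n_\tau$ pairs to zero with constants and with integrals against $d\bar W$. Therefore $\|n_\tau\|_s+[H\sigma]_s\le C\|T^*\mu\|$. Now $e\le|n_\tau|$, and $[p\sigma]_s\le[H\sigma]_s+C\|n_\tau\|_s$ by \eqref{car}. So \eqref{dual} gives
$$\|\mu\|_s\le C\|p_\tau+n_\tau\|_s\le C\|T^*\mu\| .\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s7}

First let $g\in C^\infty(\C^n)$, and let $g_1,g_2$ be its $C^{0,1}$ and $C^{1,1}$ norms in a ball containing $\bar D$. Fix a compact $\Gamma_0\subset D$ and a small $\delta>0$. Let $u_\delta$ solve the homogeneous problem in $D_\delta$ with boundary data $g$. Constants written $C_\delta$ or $c_\delta$ may depend on $\delta$ and $g$. Constants written $C$ depend only on $D$ and $\Gamma_0$.

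\emph{Step 1: extension of $u_\delta$.} The function $\rho_\delta=\delta^\eta-(-\rho)^\eta$ is strictly psh in $D$ and vanishes on $\pa D_\delta$. For large $k$, both $k\rho_\delta+g$ and $k\rho_\delta-g$ are psh in $D_{\delta/2}$. Hence $g+k\rho_\delta\le u_\delta\le g-k\rho_\delta$ in $D_\delta$. Extend $u_\delta$ by $g+k\rho_\delta$ outside $D_\delta$. The extension is continuous and psh in $D_{\delta/2}$, and there
\begin{equation}\label{ext}
u_\delta\le g+C_\delta|\rho+\delta| .
\end{equation}

\emph{Step 2: an almost optimal process.} Let $z_0\in\Gamma_0$ and $\kappa>0$. By (F2), there is a smooth psh $w$ with $\det(w_{j\bar k})=\kappa^n$ in $D_\delta$ and $w=g$ on $\pa D_\delta$. Clearly $w\le u_\delta$. Let $\mathsf w(z)$ be the Hermitian matrix with $\LL w(v)=v^*\mathsf wv$, and let $\sigma(z)$ be the positive square root of $\mathsf w^{-1}/\tr\mathsf w^{-1}$. The solution of $dz=\sigma(z)dW$, stopped on $\pa D_\delta$, is $\delta$-admissible. The drift of $w(z_t)$ is $n/\tr\mathsf w^{-1}\le\kappa$. Therefore
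\begin{equation}\label{opt}
Eg(z_\tau)\le u_\delta(z_0)+C\kappa .
\end{equation}

\emph{Step 3: two quasiderivatives.} Let $\xi_0$ be a unit vector. Proposition \ref{RH} with $q=6$ gives $(A,\pi)$ such that
$$\xi_t=\xi_0+\int_0^tA\,dW-\int_0^t\sigma\pi\,dt'\qquad\text{satisfies}\qquad d\rho(z_\tau)\xi_\tau=0 .$$
Here $d\rho$ and $D^2\rho$ denote the real differential and the real Hessian. By \eqref{car} and the Burkholder--Davis--Gundy inequalities, $\sup|\xi_t|^2$, $\int|A|^2dt$ and $\int|\pi|^2dt$ are bounded in $L^3$. So we can apply Proposition \ref{RH} again, with $q=3$. It gives $(\hat A,\hat\pi)$ such that
$$\eta_t=\int_0^t\hat A\,dW-\int_0^t(\sigma\hat\pi+A\pi)\,dt'$$
satisfies
$$d\rho(z_\tau)\eta_\tau+\tfrac12D^2\rho(z_\tau)(\xi_\tau,\xi_\tau)=0 .$$
Put $M_t=2\re\int_0^t\bar\pi\cdot dW$, and define $\hat M_t$ in the same way from $\hat\pi$. By the same inequalities, there is a random variable $\Theta\ge1$ with $\|\Theta\|_6\le C$ such that
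\begin{align*}
\sup_t(|\xi_t|+|M_t|)+\Big(\int_0^\tau(|A|^2+|\pi|^2)dt\Big)^{1/2}&\le\Theta,\\
\sup_t(|\eta_t|+|\hat M_t|)+\Big(\int_0^\tau(|\hat A|^2+|\hat\pi|^2)dt\Big)^{1/2}&\le\Theta^2 .
\end{align*}

\emph{Step 4: the perturbed process.} For small real $h$ put $\pi^h=h\pi+h^2\hat\pi$ and
\begin{align*}
Z_t&=z_0+h\xi_0+\int_0^t(\sigma+hA+h^2\hat A)(dW-\pi^hdt'),\\
m_t&=\exp\Big(hM_t+h^2\hat M_t-\int_0^t|\pi^h|^2dt'\Big).
\end{align*}
Let $\tau'$ be the minimum of $\tau$, the first time that $|\log m_t|=1$, and the first time that $|Z_t-z_t|$ equals half the distance from $D_\delta$ to $\pa D_{\delta/2}$. By Girsanov's theorem, under the probability $m_{\tau'}P$ the process $W_t-\int_0^{t\wedge\tau'}\pi^hdt'$ is a Wiener process. So $u_\delta(Z_{t\wedge\tau'})$ is a bounded submartingale under this probability, and
\begin{equation}\label{sub}
u_\delta(z_0+h\xi_0)\le E\big[m_{\tau'}u_\delta(Z_{\tau'})\big].
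\end{equation}

On the event $\{|h|\Theta\le c_\delta\}$, with $c_\delta$ small, we have $\tau'=\tau$ and
$$|Z_\tau-z_\tau-h\xi_\tau-h^2\eta_\tau|\le3|h\Theta|^3,\qquad|m_\tau-1-hM_\tau|\le Ch^2\Theta^2 .$$
By the two tangency conditions in Step 3, $|\rho(Z_\tau)+\delta|\le C|h\Theta|^3$ on this event. Put $\Lambda=dg(z_\tau)\xi_\tau+g(z_\tau)M_\tau$. Then \eqref{ext} and Taylor's formula give
$$m_{\tau'}u_\delta(Z_{\tau'})\le g(z_\tau)+h\Lambda+Cg_2h^2\Theta^2+C_\delta|h\Theta|^3 .$$
Outside the event the same inequality holds with a larger $C_\delta$, because the left side is bounded, $|\Lambda|\le Cg_1\Theta$ and $|h|\Theta>c_\delta$. By \eqref{opt} and \eqref{sub},
\begin{equation}\label{main}
u_\delta(z_0+h\xi_0)\le u_\delta(z_0)+C\kappa+hE\Lambda+Cg_2h^2+C_\delta|h|^3 .
\end{equation}
Here $E\Lambda$ does not depend on $h$, $|E\Lambda|\le Cg_1$, and no constant depends on $\kappa$.

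\emph{Step 5: conclusion.} Use \eqref{main} once for $h$, and once for $h$ and $-h$ added together. Let $\kappa\downarrow0$ and then $h\downarrow0$. For all $z_0\in\Gamma_0$ and all unit vectors $\xi_0$ we get
\begin{gather*}
\limsup_{h\downarrow0}\frac{u_\delta(z_0+h\xi_0)-u_\delta(z_0)}h\le Cg_1,\\
\limsup_{h\downarrow0}\frac{u_\delta(z_0+h\xi_0)+u_\delta(z_0-h\xi_0)-2u_\delta(z_0)}{h^2}\le Cg_2 .
\end{gather*}
So on every ball in $\Gamma_0$, the function $u_\delta$ has Lipschitz constant at most $Cg_1$, and $u_\delta-Cg_2|z|^2$ is concave. Since $\Delta u_\delta\ge0$, it follows that $|D^2u_\delta|\le Cg_2$ there. By the comparison principle, $|u_\delta-u|\le\max_{\pa D_\delta}|g-u|\to0$. Thus $u$ obeys the same two bounds.

Finally, let $g\in C^\gamma(\pa D)$ have norm $1$. Let $k=1$ if $\gamma\le1$, and $k=2$ otherwise. Extend $g$ to $\C^n$ and mollify it at scale $h$. The result is within $Ch^\gamma$ of $g$, and its $C^{k-1,1}$ norm is at most $Ch^{\gamma-k}$. By the comparison principle and the bounds just proved, the $k$-th differences of $u$ with step $h$ are locally at most $Ch^\gamma$. This is the required estimate. \qed

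\section{Proof of Theorem \ref{t2}}\label{s8}

By (F4), $u\in C^\alpha(\bar D)$ for some $\alpha\in(0,1)$. Let $\Sigma$ be the relatively closed set of points of $D$ near which $u$ is not smooth. Let $u_0$ solve \eqref{MA} with the same $g$ and with zero right-hand side. By Theorem \ref{t1}, $u_0\in C^{1,\beta}_{loc}(D)$.

The exponent in the next lemma arises as in Urbas's theorem for the real equation \cite{Ur}; compare also \cite{DH}.

\begin{lemma}\label{strict}
We have $u<u_0$ in $D$.
\end{lemma}

\begin{proof}
Let $B\Subset D$ be a ball with center $z_0$, and let $G$ be the mollification of $u_0$ at a small scale $h$. On $\bar B$ we have $|G-u_0|\le Ch^{1+\beta}$ and $\|G\|_{C^{1,1}}\le Ch^{\beta-1}$. Let $w$ be the smooth psh solution of $\det(w_{j\bar k})=\inf_Bf$ in $B$ with $w=G$ on $\pa B$.

By (F3), $|D^2w|\le Ch^{\beta-1}$ in $\frac12B$. The equation then gives $\LL w(v)\ge c\,h^{(1-\beta)(n-1)}|v|^2$ there. Fix $\chi\in C_0^\infty(\frac12B)$ with $\chi(z_0)=1$. For small $c'>0$ independent of $h$, the function $w+c'h^{(1-\beta)(n-1)}\chi$ is psh. By the comparison principle it is at most $u_0+Ch^{1+\beta}$, and also $u\le w+Ch^{1+\beta}$. Therefore
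$$u_0(z_0)-u(z_0)\ge c'h^{(1-\beta)(n-1)}-2Ch^{1+\beta}.$$
The right side is positive for small $h$, because $\beta>1-2/n$.
\end{proof}

The next proof uses mollification with a variable radius, an idea of Kiselman \cite{Ki} and Demailly \cite{De}. It compares $u$ with a mollification at a contact point, as in \cite{DH}.

\begin{lemma}\label{sing}
Let $w$ be smooth and strictly psh near a point $a\in\Sigma$. Then the restriction of $w-u$ to $\Sigma$ does not have a local maximum at $a$.
\end{lemma}

\begin{proof}
Suppose that it does. Subtract from $w$ a constant and a small multiple of $|z-a|^2$, and put $\phi=w-u$. We then have a ball $B$ centered at $a$, with $2B\Subset D$, and a number $b>0$ such that $\LL w(v)\ge c|v|^2$ on $\bar B$ and
$$\phi(a)=0,\qquad\phi\le0\ \text{ on }\Sigma\cap\bar B,\qquad\phi\le-2b\ \text{ on }\Sigma\cap\pa B.$$

Let $\omega$ be a smooth, radial, radially nonincreasing probability density supported in the unit ball. Put
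$$u_t(z)=\int u(z+ty)\omega(y)\,dy,\qquad\dot u_t=t\,\pa_tu_t .$$
The function $u_t$ is increasing and convex in $\log t$. For $z\in\bar B$ and small $t$,
\begin{equation}\label{hol}
0\le u_t-u\le Ct^\alpha,\qquad\dot u_t+t|\nabla u_t|\le Ct^\alpha .
\end{equation}
Integration by parts gives
\begin{equation}\label{lap}
\dot u_t(z)=t^2\int\Delta u(z+ty)\,\omega_1(y)\,dy,\qquad\omega_1(y)=\int_{|y|}^1\varrho\,\omega(\varrho)\,d\varrho\le\omega(y).
\end{equation}

Put $L=2/(\alpha b)$ and $N=1+2/\alpha$. Fix $\gamma\in(0,1/2)$ so small that $1+\beta':=2(1-\gamma)/(1+\gamma)$ is as close to $2$ as (F5) requires. Let $\Omega=\{z\in B:L\phi(z)<\gamma\}$. For small $h>0$, $z\in\bar\Omega$ and $\theta\in[h^N,h]$, define
$$t=t(z,\theta)=\theta h^{-L\phi(z)},\qquad G(z,\theta)=u_t(z)-u(z)-K\theta^2h^{-2\gamma}.$$
Note that $t\le\theta h^{-\gamma}\le h^{1/2}$. We claim that if $K$ is large, then
\begin{equation}\label{claim}
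G\le Ch^2\qquad\text{for all small }h .
\end{equation}

\emph{The boundary cases.} If $\theta=h^N$ or $\phi(z)\le-b$, then $t\le h^{2/\alpha}$, and $G\le Ch^2$ by \eqref{hol}. The set $\pa\Omega\cap\{\phi\ge-b\}$ is compact and disjoint from $\Sigma$. On it $u_t-u\le Kt^2$ for large $K$ and small $t$, so $G\le0$.

\emph{The interior case.} Fix $h$, and suppose that $\max G$ exceeds the bound found in the boundary cases. By (F2) and the comparison principle, $u$ is a uniform limit in $2B$ of smooth solutions with the same $f$. Replace $u$ by a close approximant in the definitions of $\phi$, $t$ and $G$, keeping $\Omega$ fixed. Then $G$ attains its maximum at a point $(z,\theta)$ with $z\in\Omega$ and $\theta>h^N$. Since $t$ is bounded below for fixed $h$, we may assume that the second inequality in \eqref{hol} still holds at the radii in question, and that $t^2\le2\theta^2h^{-2\gamma}$.

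At the maximum point $\pa_\theta G\ge0$, so
\begin{equation}\label{big}
\dot u_t\ge2K\theta^2h^{-2\gamma}\ge Kt^2 .
\end{equation}
Put $l=L\log(1/h)\ge1$ and $\ve=l\dot u_t>0$. The condition $\nabla_zG=0$ reads $(1+\ve)\nabla\phi=\nabla w-\nabla u_t$. By \eqref{hol}, the quantity $\ve+lt|\nabla\phi|$ is at most $Clh^{\alpha/2}$, which is small.

Let $k(x)=2l\,\pa\phi(z)\cdot(x-z)$, and let $H$ be the complex Hessian at $x=z$ of
$$x\mapsto\int u\big(x+te^{k(x)}y\big)\omega(y)\,dy=u_{t\exp\re k(x)}(x).$$
Write $\mathsf u$ for the complex Hessian matrix of $u$. Then
$$H=\int J_y^*\,\mathsf u(z+ty)\,J_y\,\omega(y)\,dy,\qquad J_yv=v+2lt(\pa\phi(z)\cdot v)\,y .$$
The matrices $J_y$ are close to the identity. The function $\log|\det J_y|=\log|1+2lt\,\pa\phi(z)\cdot y|$ is pluriharmonic in $y$, so its mean is zero. By the concavity of $\log\det$ and the smoothness of $\log f$,
\begin{equation}\label{low}
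\log\det H\ge\int\log f(z+ty)\,\omega(y)\,dy\ge\log f(z)-Ct^2 .
\end{equation}

The functions $\log t(x,\theta)$ and $\log t+\re k(x)$ agree to first order at $x=z$. Hence the Levi form of $G(\cdot,\theta)$ at $z$ is $H+\ve\LL\phi-\LL u$, and it is nonpositive. Since $\phi=w-u$,
\begin{equation}\label{up}
H+c\,\ve I\le(1+\ve)\,\mathsf u(z).
\end{equation}
Let $\lambda_1$ be the smallest eigenvalue of $H$. Taking determinants in \eqref{up} and using \eqref{low} and \eqref{big}, we get for large $K$
$$\log(1+c\,\ve/\lambda_1)\le n\ve+Ct^2\le(n+1)\ve .$$
As $\ve\le1$, this bounds $\lambda_1$ from below. Also $\det H\le2^nf(z)$ by \eqref{up}. So $\tr H\le C$, with $C$ independent of $K$ and $h$. On the other hand, by \eqref{lap} and \eqref{big},
$$\tr H\ge c\int\Delta u(z+ty)\,\omega(y)\,dy\ge c\,\dot u_t/t^2\ge cK .$$
For large $K$ this is a contradiction, which proves \eqref{claim}.

\emph{Conclusion.} We return to the original $u$ and take $\theta=h$ in \eqref{claim}. In the neighborhood $B\cap\{L|\phi|<\gamma\}$ of $a$ we have $t(z,h)\ge h^{1+\gamma}$. Hence, in this neighborhood,
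$$u_t-u\le Ct^{1+\beta'}\qquad\text{for all small }t .$$
By convexity in $\log t$, the same bound holds for $\dot u_t$. By \eqref{lap}, the measure $\Delta u$ then gives mass at most $Ct^{2n-1+\beta'}$ to balls of radius $t$ near $a$. The standard estimate for Newtonian potentials shows that $u\in C^{1,\beta'}$ near $a$. By (F5), $u$ is smooth near $a$, contrary to $a\in\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Suppose that $x\in\Sigma$. By Lemma \ref{strict}, $3\kappa:=u_0(x)-u(x)>0$. Choose $\delta$ so small that $x\in D_\delta$ and $u_0-u<\kappa$ on $\pa D_\delta$. Mollify $u_0$ and add a small multiple of $|z|^2$. This gives a smooth strictly psh $w$ near $\bar D_\delta$ with $|w-u_0|<\kappa$.

Then $w-u>2\kappa$ at $x$, and $w-u<2\kappa$ on $\pa D_\delta$. So the maximum of $w-u$ over $\Sigma\cap\bar D_\delta$ is attained in $D_\delta$. This contradicts Lemma \ref{sing}. Hence $\Sigma$ is empty.
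\end{proof}

\end{document}
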